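\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\ii}{\mathbf i}
\newcommand{\CC}{\mathbb C}\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\D}{\mathbb D}\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cV}{\mathcal V}
\newcommand{\cS}{\mathcal S}\newcommand{\cP}{\mathcal P}\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Probabilistic conformal blocks on surfaces of arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

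\begin{abstract}
Ghosal, Remy, Sun and Sun expressed the one-point Virasoro conformal block on the torus, for central charge $c>25$, through Gaussian multiplicative chaos (GMC). They proposed the extension to all surfaces as a long term goal. We give such a construction. For every genus, every number of punctures and every pants decomposition, the block is an absolutely convergent expectation of an explicit functional of independent GMC measures on the circle, two for each pants curve. The external weights are arbitrary complex numbers, the internal momenta range over a complex neighborhood of the real line, and the formula holds on the whole sewing polydisc. In the necklace and comb channels we prove a second formula, by fractional moments of GMC. Its one-point case is the formula of Ghosal, Remy, Sun and Sun, extended to the whole unit disk.
\end{abstract}
\maketitle

\section{Introduction}

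The conformal bootstrap \cite{BPZ} computes the correlation functions of a two dimensional conformal field theory by cutting a surface into pairs of pants. The part of the answer fixed by the Virasoro algebra is the {\bf conformal block}, a formal power series with one variable for each cutting curve. Its coefficients contain inverses of Gram matrices of growing size, and its definition involves no probability.

The blocks of Liouville theory have central charge
\[
c=1+6Q^2>25,\qquad Q=\frac\gamma2+\frac2\gamma,\qquad \gamma\in(0,2).
\]
Write $\Delta(P)=\frac14(Q^2+P^2)$ and $\Delta_\alpha=\frac\alpha2(Q-\frac\alpha2)$. Ghosal, Remy, Sun and Sun \cite[Theorem 1.1]{GRSS} found that one of these blocks is a moment of {\bf Gaussian multiplicative chaos} (GMC). For $\alpha\in(-\frac4\gamma,Q)$, $P\in\RR$ and real nome $q\in(0,1)$, they consider a normalized GMC moment of order $-\alpha/\gamma$. They show that it extends analytically near $q=0$, and to $|q|<\frac12$ if $\alpha\ge0$. Its Taylor series is the one-point torus block with external weight $\Delta_\alpha$ and internal weight $\Delta(P)$. In \cite[Section 1.3]{GRSS} they announce an analog for the four-point sphere and propose a GMC construction for all punctured surfaces as a long term goal.

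In this paper we construct the blocks of all surfaces, in all channels, from GMC.

\subsection{Summary of results}
Let $\D$ be the unit disk. Let $(\zeta_k)_{k\ge1}$ be independent standard complex Gaussians, so that $\E|\zeta_k|^2=1$. The field
\begin{equation}\label{eq:Y}
Y(t)=\sum_{k\ge1}\frac{\zeta_ke^{\ii kt}+\bar\zeta_ke^{-\ii kt}}{\sqrt k},\qquad t\in[0,2\pi],
\end{equation}
has covariance $-2\log|e^{\ii t}-e^{\ii t'}|$. We write $e^{\frac\gamma2Y(t)}dt$ for its GMC measure.

We describe the construction informally here; the definitions are in Section~\ref{sec:def}. Consider a surface sewn from three-pointed spheres. Let $E$ be the set of seams, let $q_e^2$ be the sewing parameters, and let $\cF(q)$ be the block. For each $e\in E$, conformally weld two disks along two independent GMC measures. This gives a random Jordan curve around $0$. Let $\theta_e$ be the logarithm of its capacity divided by its conformal radius at $0$. Now cut the surface along every seam. Close one side with the interior of the random curve, and the other side with its mirror image. The surface falls apart into random three-pointed spheres. Their uniformizing maps give a logarithmic derivative $A_i$ at each marked point $i$ and a contour integral $B$; see \eqref{eq:A} and \eqref{eq:B}.

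Give each puncture $i$ a weight $\Delta_i$, and give both ends of the seam $e$ the weight $\Delta(P_e)$. The \emph{probabilistic conformal block} is
\begin{equation}\label{eq:G}
\cG(q):=\prod_{e\in E}\frac{\sinh(\pi\gamma P_e/2)}{\pi\gamma P_e/2}\;
\E\Big[\exp\Big(cB+\sum_i\Delta_iA_i-\frac12\sum_{e\in E}P_e^2\theta_e\Big)\Big].
\end{equation}
Let $\cP:=\{P\in\CC:\Re(P^2)>-4/\gamma^2\}$, an open neighborhood of $\RR$.

\begin{theorem}\label{thm:main}
Let $\gamma\in(0,2)$. Fix a sewing datum (Definition~\ref{def:datum}) of any genus, with any number of punctures. Let the external weights be any complex numbers, and let $P_e\in\cP$ for all $e\in E$. Then the expectation \eqref{eq:G} converges absolutely for every $q\in\D^E$. The function $\cG$ is holomorphic on $\D^E$, and its Taylor series at $0$ is the conformal block $\cF$.
\end{theorem}

For the one-point torus, Theorem~\ref{thm:main} removes the restrictions $\alpha\in(-\frac4\gamma,Q)$ and $P\in\RR$ of \cite{GRSS}, and it holds for all $|q|<1$. Its integrand differs from the one in \cite{GRSS}. Our second result extends the moment formula itself.

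Fix $N\ge1$, real numbers $\alpha_1,\dots,\alpha_N$ and $P_1,\dots,P_{N+1}$, and independent copies $Y^1,\dots,Y^N$ of $Y$ with modes $\zeta^j_k$. Set
\begin{equation}\label{eq:M}
M_j:=\int_0^{2\pi}\big(2\sin\tfrac t2\big)^{-\frac{\alpha_j\gamma}2}e^{\frac\gamma4(P_j+P_{j+1})t}e^{\frac\gamma2Y^j(t)}dt,
\qquad s_j:=\frac{-\alpha_j+\ii(P_j-P_{j+1})}\gamma.
\end{equation}
Let $\xi_k\in\CC^N$ have coordinates $\zeta_k^j+\frac{\alpha_j}{2\sqrt k}$, and let $\xi_k^*$ be its conjugate transpose. Let $T_k$ be the weighted cyclic shift $(T_kw)_j=q_j^{2k}w_{j-1}$ on $\CC^N$. Define
\begin{equation}\label{eq:W}
W(q):=\prod_{k\ge1}\frac{\exp\big(2\,\xi_k^*T_k(1+T_k)^{-1}\xi_k\big)}{\det(1+T_k)}.
\end{equation}

\begin{theorem}\label{thm:moment}
Let $\gamma\in(0,2)$ and $\alpha_j\in(-\frac4\gamma,Q)$. Then $\E[M_j^{s_j}]\ne0$, and
\begin{equation}\label{eq:moment}
\E\Big[W(q)\prod_{j=1}^NM_j^{s_j}\Big]\Big/\prod_{j=1}^N\E\big[M_j^{s_j}\big]
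\end{equation}
converges absolutely and is holomorphic for $q\in\D^N$.
\begin{enumerate}
\item[(a)] If $P_{N+1}=P_1$, it equals the $N$-point torus block in the necklace channel, with external weights $\Delta_{\alpha_j}$ and internal weights $\Delta(P_j)$.
\item[(b)] At $q_1=0$, it equals the $(N+2)$-point sphere block in the comb channel, with external weights $\Delta(P_1),\Delta_{\alpha_1},\dots,\Delta_{\alpha_N},\Delta(P_{N+1})$ and internal weights $\Delta(P_2),\dots,\Delta(P_N)$.
\end{enumerate}
\end{theorem}

For $N=1$, $P_2=P_1$ and $q\in(0,1)$, the expression \eqref{eq:moment} is the probabilistic block of \cite{GRSS}; see Remark~\ref{rmk:GRSS}. So Theorem~\ref{thm:moment} contains \cite[Theorem 1.1]{GRSS} and extends it to $|q|<1$ for every $\alpha\in(-\frac4\gamma,Q)$.

Blocks on general surfaces are obtained in \cite{GKRV,BGKRX} from the spectral decomposition of Liouville amplitudes. There a block is a sum over descendant states, and its convergence is proved in \cite{GKRV} for almost all real momenta. Convergence has also been studied through Nekrasov sums \cite{ABT,LF}. In the present paper convergence is a by-product. The new content is the representation of each individual block as one expectation. We know of no earlier representation of this kind in genus at least two.

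\subsection{Summary of method}
The proof in \cite{GRSS} uses BPZ equations, shift equations and the AGT correspondence. We use Ward identities instead.
\begin{enumerate}
\item[1.] A univalent function $g$ defines a \emph{coherent state} $\Omega(g)$ in a completed Verma module \cite{Kir,BB}. When $g$ comes from the welding of two GMC measures, a weighted average of $\Omega(g)\otimes\Omega(\bar g)$ is the inverse Gram matrix (Section~\ref{sec:complete}). Measures with this property were sought by Airault and Malliavin \cite{AM}, and Kontsevich and Suhov \cite{KS} suggested the link with SLE; see \cite{Nair} for a formal argument. The key integration by parts formula, with central charge $26-c_{\rm SLE}$, is due to Baverez and Jego \cite{BJ}. We derive the weighted polynomial version that we need from conformal restriction, following the variational approach of \cite{CP,GQW}.
\item[2.] The three-point form on three coherent states is the exponential of an explicit quantity (Section~\ref{sec:vertex}). This quantity is bounded, because normalized univalent functions form a compact family. Steps 1 and 2 give Theorem~\ref{thm:main}.
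\item[3.] For Theorem~\ref{thm:moment}, one Gaussian integration by parts shows that a GMC moment is the kernel of a chiral vertex operator (Section~\ref{sec:moment}). This is a probabilistic counterpart of Teschner's construction \cite{Tes} by complex powers of a screening charge.
\end{enumerate}

\subsection{Outlook}
The expectation \eqref{eq:G} converges absolutely only if all $P_e$ lie in $\cP$, so other internal weights need a different formula. The endpoint $c=25$ is covered by Remark~\ref{rmk:critical}. We make no claim for $c<25$, and we do not study changes of pants decomposition.

\section{Probabilistic construction of the conformal block}\label{sec:def}

We define $\cF$ and $\cG$, and then reduce Theorem~\ref{thm:main} to two propositions. Throughout, $\Res$ is the coefficient of $z^{-1}$ in a Laurent series, $\cS f$ is the Schwarzian derivative, and $f^*u:=(u\circ f)/f'$ is the pullback of a vector field.

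\subsection{Definition of the conformal block}
For $u=\sum u_nz^{n+1}$ put $L(u)=\sum u_nL_n$. The Virasoro relations are
\begin{equation}\label{eq:vir}
[L(u),L(v)]=L(u'v-uv')+\tfrac c{12}\Res(u'''v).
\end{equation}
Let $\cV_\Delta$ be the Verma module with highest weight vector $|\Delta\rangle$, and let $\widehat\cV_\Delta$ be the direct product of its levels. The Shapovalov form $\langle\cdot,\cdot\rangle$ is the bilinear form for which $|\Delta\rangle$ has square $1$ and $L_n$ is adjoint to $L_{-n}$. By the Kac determinant formula \cite{KR}, it is non-degenerate when $c\ge25$ and $\Re\Delta>0$. This includes $\Delta=\Delta(P)$ with $P\in\cP$. Let $C_l(\Delta)=\sum_\lambda\xi_\lambda\otimes\xi^\lambda$, where $(\xi_\lambda)$ and $(\xi^\lambda)$ are dual bases of level $l$.

\begin{define}\label{def:datum}
A \emph{sewing datum} consists of the following:
\begin{itemize}
\item finitely many Riemann spheres, each with three marked points $x_i\in\CC$;
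\item a set $E$ of disjoint pairs of marked points;
\item for each paired point, a univalent map $\psi_i:\D\to\CC$ with $\psi_i(0)=x_i$.
\end{itemize}
On each sphere, the images of the $\psi_i$ must be disjoint and contain no other marked point. Unpaired points are called \emph{external}, and for them we put $\psi_i(z)=x_i+z$.
\end{define}

Identifying $\psi_i(z)$ with $\psi_j(q_e^2/z)$ for each $e=\{i,j\}$ gives a punctured surface with a pants decomposition. Every such surface and decomposition arises in this way with $q\in\D^E$, as one sees by taking disjoint collars around the pants curves.

Attach a weight $\Delta_i$ to each marked point, with $\Delta_i=\Delta_j=\Delta(P_e)$ for $e=\{i,j\}$. Each sphere carries the standard three-point form $\cT$ on $\cV_{\Delta_1}\otimes\cV_{\Delta_2}\otimes\cV_{\Delta_3}$. It is the unique linear form that equals $1$ on the product of the highest weight vectors and satisfies the Ward identity
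\begin{equation}\label{eq:ward}
\sum_{i=1}^3\cT\circ L^{(i)}(\psi_i^*u)=\frac c{12}\sum_{i=1}^3\Res(\psi_i^*u\cdot\cS\psi_i)\,\cT
\end{equation}
for all meromorphic vector fields $u$ on the sphere with poles only at the $x_i$. Here $L^{(i)}$ acts on the $i$th factor. The \emph{conformal block} is the formal series
\begin{equation}\label{eq:F}
\cF(q):=\sum_{l\in\ZZ_{\ge0}^E}\prod_{e}q_e^{2l_e}\,
\Big(\bigotimes_{\text{spheres}}\cT\Big)\Big(\bigotimes_eC_{l_e}(\Delta(P_e))\otimes\bigotimes_{i\text{ external}}|\Delta_i\rangle\Big).
\end{equation}

For example, consider a sphere that is M\"obius equivalent to $(\widehat\CC;0,1,\infty)$, with coordinates $z$ at $0$ and $1/z$ at $\infty$, and with an external weight $\Delta_\alpha$ at $1$. Write $\cT(\xi_0\otimes|\Delta_\alpha\rangle\otimes\xi_\infty)=\langle\xi_\infty,V\xi_0\rangle$. Taking $u=z^{n+1}-z$ in \eqref{eq:ward} gives
\begin{equation}\label{eq:V}
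[L_n-L_0,V]=n\Delta_\alpha V\qquad(n\in\ZZ).
\end{equation}
These relations determine a linear map $V:\cV_{\Delta(P')}\to\widehat\cV_{\Delta(P)}$ from its top matrix element. Indeed, those with $n>0$ determine $V|\Delta(P')\rangle$, and those with $n<0$ determine the rest. With $\mathsf N$ the level operator, the \emph{necklace block} is
\begin{equation}\label{eq:necklace}
\Tr\big(q_1^{2\mathsf N}V_1\cdots q_N^{2\mathsf N}V_N\big),\qquad V_j:\cV_{\Delta(P_{j+1})}\to\widehat\cV_{\Delta(P_j)},
\end{equation}
where $V_j$ has external weight $\Delta_{\alpha_j}$. The \emph{comb block} is the top matrix element of $V_1q_2^{2\mathsf N}V_2\cdots q_N^{2\mathsf N}V_N$.

\subsection{Conformal welding of Gaussian multiplicative chaos}
Let $Y_r$ be \eqref{eq:Y} with $r^k\zeta_k$ in place of $\zeta_k$. The measure $e^{\frac\gamma2Y}dt$ is the weak limit in probability of $e^{\frac\gamma2Y_r-\frac{\gamma^2}8\E Y_r^2}dt$ as $r\uparrow1$.

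Let $\Sigma$ be the set of univalent functions $g(z)=z+\sum_{k\ge1}b_kz^{1-k}$ on $\{|z|>1\}$ that omit the value $0$. It is compact for locally uniform convergence, and $|b_k|\le2$. We put $\bar g(z)=\overline{g(\bar z)}$ and $g^{q}(z)=qg(z/q)$, with $g^0=\mathrm{id}$.

\begin{define}\label{def:weld}
Let $\mathsf m,\mathsf m'$ be independent copies of $e^{\frac\gamma2Y}dt$, viewed on the unit circle and divided by their total masses. Let $\varphi$ be the orientation preserving homeomorphism that carries $\mathsf m$ to $\mathsf m'$ and sends $1$ to a point sampled from $\mathsf m'$. Almost surely there is a unique Jordan curve $\eta$ with Riemann maps $f$ of its interior and $g\in\Sigma$ of its exterior, such that $f(0)=0$ and $g^{-1}\circ f=\varphi$ \cite{She,AHS1}. We set
\[
\theta:=-\log|f'(0)|,\qquad \mathsf w_P:=\frac{\sinh(\pi\gamma P/2)}{\pi\gamma P/2}\,e^{-P^2\theta/2}.
\]
\end{define}

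Let $\mu$ be Zhan's $\mathrm{SLE}_{\gamma^2}$ loop measure \cite{Zhan}, restricted to loops that separate $0$ from $\infty$. Write the exterior Riemann map of such a loop as $G=e^\rho g$, with $\rho\in\RR$ and $g\in\Sigma$. Put $\theta=\rho-\log|f'(0)|$, where $f$ is an interior map fixing $0$. By scale invariance we may normalize $\mu=d\rho\otimes\nu$, where $\nu$ is a rotation invariant probability measure on curves of capacity $1$. In Appendix~\ref{sec:law} we deduce the next lemma from known welding theorems.

\begin{lemma}\label{lem:law}
The law of $\eta$ is proportional to $e^{(2-Q^2/2)\theta}\nu$. The variable $e^{-P^2\theta/2}$ is integrable if and only if $P\in\cP$, and then $\E[\mathsf w_P]=1$.
\end{lemma}

\subsection{Definition and analyticity of $\cG(q)$}
Fix one sphere of the datum. For each of its paired points choose $g_i\in\Sigma$ and $q_i\in\D$, and take $r$ with $\max|q_i|<r<1$. Let $D_i\ni0$ be the domain bounded by $g_i^{q_i}(\{|z|=r\})$. Glue the domains $D_i$ to
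\[
O:=\widehat\CC\setminus\bigcup_i\psi_i(\{|z|\le|q_i|\})
\]
by identifying $g_i^{q_i}(z)$ with $\psi_i(z)$ for $|q_i|<|z|<r$. The result is a sphere. Uniformizing it gives univalent maps $\Phi$ on $O$ and $\Psi_i$ on $D_i$ with
\begin{equation}\label{eq:glue}
h_i:=\Phi\circ\psi_i=\Psi_i\circ g_i^{q_i},\qquad \Phi(x)=x+O(1/x)\text{ at }\infty.
\end{equation}
At an external point we set $g_i=\mathrm{id}$ and $\Psi_i=\Phi\circ\psi_i$. Put $y_i=\Psi_i(0)$. For $\{i,j,k\}=\{1,2,3\}$ define
\begin{align}
A_i&:=\log\left(\frac{\Psi_i'(0)}{\psi_i'(0)}\cdot\frac{y_j-y_k}{x_j-x_k}\cdot\frac{(x_i-x_j)(x_i-x_k)}{(y_i-y_j)(y_i-y_k)}\right),\label{eq:A}\\
B&:=\frac1{24}\sum_{i\text{ paired}}\frac1{2\pi\ii}\oint_{|z|=r}\log h_i'\;d\log\frac{\psi_i'}{(g_i^{q_i})'}.\label{eq:B}
\end{align}
The branch in \eqref{eq:A} is continuous in $q$ and vanishes at $q=0$. The logarithms in \eqref{eq:B} are single valued on the circle, and $B$ does not depend on their branches. Neither quantity depends on $r$.

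\begin{lemma}\label{lem:analytic}
The maps $\Phi,\Psi_i$ and the numbers $A_i,B$ are jointly continuous in $(q_i,g_i)_i$ and holomorphic in $(q_i)_i$. In particular, $A_i$ and $B$ are bounded uniformly over all $g_i\in\Sigma$ when $q$ stays in a compact set.
\end{lemma}
\begin{proof}
Fix base values of the parameters, and let $k_i^0$ be the corresponding maps $g_i^{q_i}$. Let $k_i$ be these maps for nearby parameters. Choose $\max|q_i|<r_1<r_2<r$ and a smooth radial function $\chi$ equal to $1$ near $|z|=r_1$ and to $0$ near $|z|=r_2$.

We map the base sphere to the nearby sphere as follows. Outside the curves $\psi_i(\{|z|=r_2\})$, use the identity in the chart $O$. Inside $k_i^0(\{|z|=r_1\})$, use the identity in the chart $D_i$. On the annulus in between, send $\psi_i(z)$ to $\chi k_i^0(z)+(1-\chi)k_i(z)\in D_i$.

This map is quasiconformal. Its Beltrami coefficient is holomorphic in $q$ and continuous in $(q,g)$, with values in $L^\infty$. By the Ahlfors--Bers theorem \cite{AB}, the normalized solution of the Beltrami equation depends on the parameters in the same way. Hence so do $\Phi$, $\Psi_i$, $e^{A_i}$ and $B$. The parameter space deformation retracts onto $\{q=0\}$, where $e^{A_i}=1$, so the branch in \eqref{eq:A} exists. The last claim follows from the compactness of $\Sigma$.
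\end{proof}

\begin{define}
Let $(g_e,\theta_e)_{e\in E}$ be independent copies of $(g,\theta)$ from Definition~\ref{def:weld}. For $e=\{i,j\}$, ordered in either way, set $q_i=q_j=q_e$, $g_i=g_e$ and $g_j=\bar g_e$. We define $\cG(q)$ by \eqref{eq:G}, where $i$ runs over all marked points and $B$ is the sum of \eqref{eq:B} over all spheres.
\end{define}

\subsection{Coherent states and a two-step reduction}
Every formal series $g=z+\sum_{k\ge1}b_kz^{1-k}$ is the time one flow of a unique formal vector field $u\in\CC[[z^{-1}]]$. Put $U(g)=e^{-L(u)}$, acting on $\widehat\cV_\Delta$. Exponentiating \eqref{eq:vir} gives the standard rules for a change of coordinate (see \cite{BB}):
\[
U(g\circ h)=U(h)U(g),\qquad U(g)^{-1}L(g^*v)U(g)=L(v)+\tfrac c{12}\Res(g^*v\cdot\cS g).
\]
The \emph{coherent state} is $\Omega(g):=U(g)|\Delta\rangle$. Its level $l$ component $\Omega_l(g)$ is a polynomial in the $b_k$, homogeneous of degree $l$ when $\deg b_k=k$. Thus $\Omega(g^q)=\sum_lq^l\Omega_l(g)$. The two rules imply
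\begin{align}
\delta\Omega(g)&=-L(\delta g/g')\,\Omega(g)&&\text{for a variation }\delta g\in\CC[[z^{-1}]],\label{eq:C1}\\
L(g^*v)\,\Omega(g)&=\big(\Delta v'(0)+\tfrac c{12}\Res(g^*v\cdot\cS g)\big)\Omega(g)&&\text{for }v\in w\CC[w].\label{eq:C2}
\end{align}

\begin{prop}\label{prop:complete}
Let $P\in\cP$ and $\Delta=\Delta(P)$, and let $g$ be as in Definition~\ref{def:weld}. Then
\[
\E\big[\mathsf w_P\,\Omega_l(g)\otimes\Omega_{l'}(\bar g)\big]=\delta_{ll'}\,C_l(\Delta)\qquad\text{for all }l,l'\ge0.
\]
\end{prop}

\begin{prop}\label{prop:vertex}
Fix one sphere, any complex weights, and any $g_i\in\Sigma$ at its paired points. Then the formal series $\cT\big(\bigotimes_i\Omega(g_i^{q_i})\big)$ is the Taylor series in $q$ of $\exp(cB+\sum_i\Delta_iA_i)$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main} given Propositions~\ref{prop:complete} and~\ref{prop:vertex}]
The function $\cG$ is the expectation of $\exp(cB+\sum_i\Delta_iA_i)\prod_e\mathsf w_{P_e}$. By Lemma~\ref{lem:analytic}, the exponential is holomorphic on $\D^E$ and has a deterministic bound on each compact subset. By Lemma~\ref{lem:law}, the product is integrable. So $\cG$ is holomorphic, and by Cauchy's formula its Taylor series can be computed under the expectation. By Proposition~\ref{prop:vertex} and independence, this series is
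\[
\Big(\bigotimes_{\text{spheres}}\cT\Big)\Big(\bigotimes_e\sum_{l,l'}q_e^{l+l'}\,\E\big[\mathsf w_{P_e}\Omega_l(g_e)\otimes\Omega_{l'}(\bar g_e)\big]\otimes\bigotimes_{i\text{ external}}|\Delta_i\rangle\Big).
\]
By Proposition~\ref{prop:complete}, it equals \eqref{eq:F}.
\end{proof}

\begin{remark}\label{rmk:critical}
The proof uses the curve only through the conclusions of Lemma~\ref{lem:law}, and the facts about $\mu$ used below hold for $\gamma^2\le4$. Hence Theorem~\ref{thm:main} also holds for $\gamma=2$, that is $c=25$, if the curves are sampled directly from $\nu$.
\end{remark}

\section{Ward identities for the welded curve}\label{sec:complete}

In this section we prove Proposition~\ref{prop:complete}. For $k\ge0$ write
\[
\frac{g^{k+1}}{g'}=\sum_{j=0}^ka_{kj}z^{j+1}+u_k\quad\text{with }u_k\in\CC[[z^{-1}]],\qquad \omega_k:=\frac{(g')^2}{g^{k+2}}.
\]
Fix $n\ge1$, and set $\beta_k:=\Res(z^{n+1}\omega_k)$ and $\sigma_n:=\Res(z^{n+1}\cS g)$. The $a_{kj}$, the $\beta_k$, $\sigma_n$ and the coefficients of $u_k$ are polynomials in the $b_j$, and $\beta_k$ is homogeneous of degree $n-k$.

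The number $\beta_k$ is the coefficient of $w^{k+1}$ in $(z^{n+1}g')\circ g^{-1}(w)$. So $v_n(w):=\sum_{k=0}^n\beta_kw^{k+1}$ satisfies
\begin{equation}\label{eq:inverse}
g^*v_n=z^{n+1}+r_n,\qquad r_n:=\sum_{k=0}^n\beta_ku_k,\qquad\text{and}\qquad\sum_{k=j}^n\beta_ka_{kj}=\delta_{nj}\quad(0\le j\le n).
\end{equation}
Let $\mathsf D$ be the derivation of $\CC[b_j,\bar b_j:j\ge1]$ defined by $\mathsf Dg=r_ng'$ and $\mathsf D\bar g=z^{1-n}\bar g'$.

\begin{lemma}\label{lem:ibp}
For $P\in\cP$, $\Delta=\Delta(P)$ and every polynomial $F(b,\bar b)$,
\[
\E\Big[\mathsf w_P\Big(\mathsf DF+\big(\Delta\beta_0+\tfrac c{12}\sigma_n\big)F\Big)\Big]=0.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:complete} given Lemma~\ref{lem:ibp}]
Apply \eqref{eq:C2} to $v_n$. Since $\cS g=O(z^{-4})$, we have $\Res(r_n\cS g)=0$. Together with \eqref{eq:C1} and \eqref{eq:inverse}, this gives
\[
L_n\Omega(g)=\big(\mathsf D+\Delta\beta_0+\tfrac c{12}\sigma_n\big)\Omega(g),\qquad \mathsf D\Omega(\bar g)=-L_{-n}\Omega(\bar g).
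\]
Define $I:\cV_\Delta\to\widehat\cV_\Delta$ by $I\xi=\E[\mathsf w_P\langle\xi,\Omega(g)\rangle\,\Omega(\bar g)]$. Applying Lemma~\ref{lem:ibp} to the components of $\langle\xi,\Omega(g)\rangle\Omega(\bar g)$ gives $IL_{-n}=L_{-n}I$ for all $n\ge1$.

The law of $(g,\theta)$ is invariant under the rotations $b_k\mapsto e^{\ii kt}b_k$, and $\E[\mathsf w_P]=1$. Therefore $I|\Delta\rangle=|\Delta\rangle$, and so $I\xi=\xi$ for all $\xi$. Since the Shapovalov form is non-degenerate, this is the claim.
\end{proof}

\subsection{Variation of the loop measure}
Let $c_{\rm m}=26-c$, the central charge of $\mathrm{SLE}_{\gamma^2}$. Let $\Lambda^*(K,K')$ be the renormalized Brownian loop mass of loops that hit both $K$ and $K'$. We use two known facts.

First, $\mu$ satisfies conformal restriction \cite{Zhan}, \cite[Lemma 2.2]{GQW}. If $\phi$ is a univalent holomorphic function on a disk $D\ni0$ with $\phi(0)=0$, and $H$ is supported on loops in $\phi(D)$, then
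\begin{equation}\label{eq:restriction}
\int H\,d\mu=\int_{\eta\subset D}H(\phi(\eta))\,e^{-\frac{c_{\rm m}}2[\Lambda^*(\phi(\eta),\phi(D)^c)-\Lambda^*(\eta,D^c)]}\,d\mu(\eta).
\end{equation}
The bracket vanishes when $\phi$ is a M\"obius map.

Second, let $\phi_t$ solve the Beltrami equation with coefficient $t\varsigma$, where $\varsigma$ is bounded with compact support outside $D$, and let $\phi_0=\mathrm{id}$ and $v=\dot\phi_0$. Then \cite[Proposition 3.1]{GQW} states that for every Jordan curve $\eta\subset D$ with exterior map $G$,
\begin{equation}\label{eq:variation}
\frac d{dt}\Big|_{t=0}\Lambda^*(\phi_t(\eta),\phi_t(D)^c)=-\frac13\Re\Big(\frac1{2\pi\ii}\oint v\,\cS(G^{-1})\,dw\Big),
\end{equation}
where the contour surrounds $\eta$ in $D$.

For $k\ge0$, define a derivation $\ell_k$ on functions of $(\rho,\theta,b,\bar b)$ by
\begin{equation}\label{eq:ell}
\begin{aligned}
\ell_k\rho&=\tfrac12a_{k0},&\ell_kg&=u_kg'+\tfrac12a_{k0}(zg'-g),\\
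\ell_k\theta&=\tfrac12(a_{k0}-\delta_{k0}),\qquad&\ell_k\bar g&=\sum_{j=1}^ka_{kj}z^{1-j}\bar g'+\tfrac12a_{k0}(z\bar g'-\bar g).
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:matter}
Let $H=\chi(\rho)e^{\lambda\theta}F(b,\bar b)$, where $\chi\in C_c^\infty(\RR)$, $F$ is a polynomial, and $e^{\lambda\theta}\in L^1(\nu)$. Then for all $k\ge0$,
\[
\int e^{k\rho}\Big(\ell_kH-\frac{c_{\rm m}}{12}\Res\Big(\frac{g^{k+1}}{g'}\cS g\Big)H\Big)d\mu=0.
\]
\end{lemma}
\begin{proof}
A loop of capacity $e^\rho$ around $0$ lies in $\{|w|\le4e^\rho\}$. Take $D=\{|w|<R\}$, with $R$ much larger than this bound on the support of $\chi$. Fix $\epsilon\in\CC$. We choose maps $\phi_t$ that fix $0$ and have $\dot\phi_0=v:=\epsilon w^{k+1}$ on $D$.

For $k\le1$, take the M\"obius flow of $v$; both sides of \eqref{eq:variation} then vanish. For $k\ge2$, let $\varsigma$ be a constant multiple of $(w/|w|)^{k+2}\mathbf 1_{2R<|w|<3R}$, and normalize $\phi_t(w)=w+O(w^3)$ at $0$. The Cauchy transform of $\varsigma$ is a nonzero multiple of $w^{k+1}$ on $D$, so we can choose the constant to get $\dot\phi_0=v$. Since $|\varsigma|$ is constant on its support, the Beltrami coefficients of $\phi_t\circ\phi_{t_0}^{-1}$ are real multiples of a single one. So \eqref{eq:variation} applies at every small $t_0$, with the field $\dot\phi_{t_0}\circ\phi_{t_0}^{-1}$.

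Let $G_t$ be the exterior map of $\phi_t(\eta)$. The map $G_t^{-1}\circ\phi_t\circ G$ preserves the unit circle. It extends across the circle by reflection, and it is smooth in $t$ by \cite{AB}. Its derivative at $t=0$ is $G^*v-\dot G/G'=:\sum_j\tau_jz^{j+1}$. This field is tangent to the circle, that is, $\tau_{-j}=-\bar\tau_j$. Also $\dot G/G'=\dot\rho z+O(1)$ with $\dot\rho$ real. These two conditions give
\[
\frac{\dot G}{G'}=e^{k\rho}\Big(\epsilon u_k+\Re(\epsilon a_{k0})z+\sum_{j=1}^k\overline{\epsilon a_{kj}}\,z^{1-j}\Big).
\]
The interior map of $\phi_t(\eta)$ is $\phi_t\circ f$, so $\log|f'(0)|$ has derivative $\delta_{k0}\Re\epsilon$. Hence $\frac d{dt}H(\phi_t(\eta))$ at $t=0$ is a linear combination of $\epsilon$ and $\bar\epsilon$, and the coefficient of $\epsilon$ is $e^{k\rho}\ell_kH$. By the chain rule for $\cS$, the integral in \eqref{eq:variation}, with its factor $\frac1{2\pi\ii}$, equals $-\epsilon e^{k\rho}\Res(g^{k+1}\cS g/g')$.

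The same computation at small $t\ne0$, together with the compactness of $\Sigma$, bounds the $t$-derivatives of $\rho$, $\theta$, each $b_j$ and $\Lambda^*$ uniformly over the loops involved. So we may differentiate \eqref{eq:restriction} under the integral. Taking the coefficient of $\epsilon$ proves the lemma.
\end{proof}

\subsection{The divergence term}
We will combine the derivations $\ell_k$ with the coefficients $\beta_k$. These coefficients depend on the curve, which produces the following extra term.

\begin{lemma}\label{lem:ghost}
We have $\sum_{k=0}^n\big(\ell_k\beta_k-\frac k2a_{k0}\beta_k\big)=\beta_0+\frac{26}{12}\sigma_n$.
\end{lemma}
\begin{proof}
The variation $\delta g=zg'-g$ sends $\beta_k$ to $-(n-k)\beta_k$. So the terms containing $a_{k0}$ add up to $-\frac n2\sum_k\beta_ka_{k0}$, which is $0$ by \eqref{eq:inverse}. The variation $\delta g=u_kg'$ sends $\omega_k$ to $u_k\omega_k'+2u_k'\omega_k=O(z^{-k-3})$. The left side of the lemma is therefore
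\[
\Res\Big(z^{n+1}(\partial_z+2\partial_y)K(z,y)\big|_{y=z}\Big),\qquad K(z,y):=\sum_{k\ge0}\omega_k(z)u_k(y)\in\CC[[z^{-1},y^{-1}]].
\]
For $|z|\gg|y|>1$, summing a geometric series gives
\[
\sum_{k\ge0}\omega_k(z)\frac{g(y)^{k+1}}{g'(y)}=\frac{g'(z)^2}{g'(y)}\Big(\frac1{g(z)-g(y)}-\frac1{g(z)}\Big).
\]
The series $K$ is the part of this expression with non-positive powers of $y$. Subtract $\frac1{z-y}-\frac1z$, which has only positive powers of $y$. What remains is holomorphic for $|y|>1$ and bounded as $y\to\infty$. Thus
\[
K(z,y)=\Big[\frac{g'(z)^2}{g'(y)(g(z)-g(y))}-\frac1{z-y}\Big]-\frac{g'(z)^2}{g'(y)g(z)}+\frac1z.
\]
With all derivatives evaluated at $y$, the bracket equals
\[
\frac32\frac{g''}{g'}+\Big(\frac56\frac{g'''}{g'}+\frac14\Big(\frac{g''}{g'}\Big)^2\Big)(z-y)+O((z-y)^2).
\]
It follows that $(\partial_z+2\partial_y)K|_{y=z}=\frac{13}6\cS g+(g'/g)^2-z^{-2}$. Now multiply by $z^{n+1}$ and take the residue.
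\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ibp}]
Put $\lambda=2-2\Delta$. By Lemma~\ref{lem:law}, the law of $\eta$ weighted by $\mathsf w_P$ is a multiple of $e^{\lambda\theta}\nu$, and $e^{\lambda\theta}\in L^1(\nu)$. By \eqref{eq:inverse} and \eqref{eq:ell}, the derivation $\sum_{k=0}^n\beta_k\ell_k$ kills $\rho$, sends $\theta$ to $-\beta_0/2$, and acts on polynomials as $\mathsf D$.

Choose $\chi$ with $\int\chi=1$. Apply Lemma~\ref{lem:matter} to $H=\chi(\rho)e^{-k\rho}e^{\lambda\theta}\beta_kF$ and sum over $0\le k\le n$. Using Lemma~\ref{lem:ghost}, we get
\[
\int e^{\lambda\theta}\Big(\mathsf DF+\Big[(\Delta-1)\beta_0+\beta_0+\frac{26}{12}\sigma_n-\frac{c_{\rm m}}{12}\sigma_n\Big]F\Big)d\nu=0.
\]
Since $26-c_{\rm m}=c$, this is the claim.
\end{proof}

\section{The three-point form on coherent states}\label{sec:vertex}

In this section we prove Proposition~\ref{prop:vertex}. It is enough to compare the two series on each complex line through $0$. So we replace $q$ by $\epsilon q$, write $g_i$ for $g_i^{\epsilon q_i}$, and denote $\partial_\epsilon$ by a dot. Put
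\[
u=\dot\Phi/\Phi',\qquad v_i=\dot\Psi_i/\Psi_i',\qquad U_i=\psi_i^*u,\qquad Z_i=g_i^*v_i,\qquad X_i=\dot g_i/g_i'.
\]
Differentiating \eqref{eq:glue} gives $U_i=Z_i+X_i$. The one-form $v_i\,\cS\Psi_i\,dw$ is holomorphic on $D_i$, and $u\,\cS\Phi\,dx$ is holomorphic on $O$. By the chain rule for $\cS$ and Cauchy's theorem,
\[
\Res Z_i(\cS h_i-\cS g_i)=0,\qquad\sum_i\Res U_i(\cS h_i-\cS\psi_i)=0.
\]
Therefore
\begin{equation}\label{eq:J}
\sum_i\Res(Z_i\,\cS g_i-U_i\,\cS\psi_i)=-\sum_i\Res(X_i\,\cS h_i)=:J.
\end{equation}
These identities remain true if we compose $\Phi$ and all $\Psi_i$ with a M\"obius map that depends holomorphically on $\epsilon$. This operation changes neither $J$ nor $A_i$.

Let $\mathcal R(\epsilon)=\cT(\bigotimes_i\Omega(g_i))\in\CC[[\epsilon]]$. We have $\mathcal R(0)=1$, and $A_i=B=0$ at $\epsilon=0$. So Proposition~\ref{prop:vertex} follows from the next two lemmas.

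\begin{lemma}
As formal series in $\epsilon$, $\dot{\mathcal R}=\big(\sum_i\Delta_i\dot A_i+\frac c{12}J\big)\mathcal R$.
\end{lemma}
\begin{proof}
Compose with a M\"obius map so that $y_i=x_i$ for all $\epsilon$. Then $v_i(0)=0$ and $v_i'(0)=\dot A_i$.

Each Taylor coefficient of $u$ in $\epsilon$ is a holomorphic vector field away from the $x_i$. By $U_i=Z_i+X_i$, it has poles of finite order at the $x_i$. So \eqref{eq:ward} applies to $u$. Also \eqref{eq:C2} applies to the power series $v_i$. Indeed, modulo $\epsilon^{l+1}$, both sides of \eqref{eq:C2} vanish for $v=O(w^{2l+2})$. By \eqref{eq:C1},
\begin{align*}
\dot{\mathcal R}&=\sum_i\cT\Big(\big(L^{(i)}(Z_i)-L^{(i)}(U_i)\big)\bigotimes_j\Omega(g_j)\Big)\\
&=\sum_i\Big(\Delta_iv_i'(0)+\frac c{12}\Res(Z_i\,\cS g_i-U_i\,\cS\psi_i)\Big)\mathcal R.
\end{align*}
We conclude by \eqref{eq:J}.
\end{proof}

\begin{lemma}
We have $\dot B=J/12$.
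\end{lemma}
\begin{proof}
We use the normalization \eqref{eq:glue}. Write $N_f=f''/f'$, so that $\cS f=N_f'-\frac12N_f^2$. Suppose $\dot f=\tau f'$. Then $\partial_\epsilon\log f'=\tau'+\tau N_f$, and for any second map $k$ an integration by parts gives
\begin{equation}\label{eq:parts}
\Res\big(N_k\,\partial_\epsilon\log f'\big)=-\Res\,\tau\Big(\cS k+\tfrac12(N_f-N_k)^2-\tfrac12N_f^2\Big).
\end{equation}
We drop the index $i$ inside the sums. Differentiating \eqref{eq:B}, integrating by parts, and using \eqref{eq:parts} three times, we find
\begin{align*}
24\dot B&=\sum\Res\big[(N_\psi-N_g)\,\partial_\epsilon\log h'+N_h\,\partial_\epsilon\log g'\big]\\
&=\sum\Res\big[U(\cS g-\cS\psi)-X\cS h\big]+\tfrac12\sum\Res\big[Z(N_h-N_g)^2-U(N_h-N_\psi)^2+XN_g^2\big].
\end{align*}
The three parts of the last sum vanish. The first consists of contour integrals of $v_iN_{\Psi_i}^2dw$, which is holomorphic on $D_i$. The second is the integral of $uN_\Phi^2dx$, which is holomorphic on $O$, around all the holes. The third vanishes because $XN_g^2=O(z^{-6})$.

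Since $X\cS g=O(z^{-4})$, we may replace $U\cS g$ by $Z\cS g$ in the first sum. By \eqref{eq:J}, that sum equals $2J$.
\end{proof}

\section{Moment formulas in the necklace and comb channels}\label{sec:moment}

We now prove Theorem~\ref{thm:moment}. This section does not use welding.

\subsection{The chiral vertex operator as a GMC moment}
The free field representation \cite{KR} acts on $\CC[x_1,x_2,\dots]$ by $L_0^P=\sum_kkx_k\partial_{x_k}+\Delta(P)$ and, for $n\ge1$,
\begin{align*}
L_n^P&=\sum_{k\ge1}kx_k\partial_{x_{k+n}}-\sum_{a+b=n}\partial_{x_a}\partial_{x_b}+(nQ-\ii P)\partial_{x_n},\\
L_{-n}^P&=\sum_{k\ge1}(k+n)x_{k+n}\partial_{x_k}-\frac14\sum_{a+b=n}ab\,x_ax_b+\frac n2(nQ+\ii P)x_n.
\end{align*}
Here and below $a,b\ge1$. For real $P$ this module is isomorphic to $\cV_{\Delta(P)}$, because the latter is irreducible and has the same graded dimension. Let $(\cdot,\cdot)$ be the bilinear form with $(1,1)=1$ for which $x_k$ is adjoint to $\frac2k\partial_{x_k}$. Then $L^{-P}_{-n}$ is adjoint to $L_n^P$ for all $n\in\ZZ$.

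Fix $\alpha\in(-\frac4\gamma,Q)$ and $P,P'\in\RR$. Let $M$ and $s$ be given by \eqref{eq:M} with $(\alpha_j,P_j,P_{j+1})=(\alpha,P,P')$. By \cite[Lemma B.2]{GRSS}, $M$ has finite moments of all real orders below $\frac4{\gamma^2}\wedge\frac2\gamma(Q-\alpha)$. Since $\Re s=-\alpha/\gamma$, we have $M^s\in L^{1+\delta}$ for some $\delta>0$. With $\xi_k=\zeta_k+\frac\alpha{2\sqrt k}$, define
\begin{equation}\label{eq:K}
\mathcal K(x,y):=\E\Big[M^s\exp\sum_{k\ge1}\Big(\sqrt k\,(x_k\bar\xi_k+y_k\xi_k)-\frac k2x_ky_k\Big)\Big].
\end{equation}
This function is entire in any finite set of its variables.

\begin{prop}\label{prop:kernel}
We have $\E[M^s]\ne0$. The map $F\mapsto(\mathcal K(x,\cdot),F)/\E[M^s]$ is the operator $V:\cV_{\Delta(P')}\to\widehat\cV_{\Delta(P)}$ that satisfies \eqref{eq:V} and has top matrix element $1$.
\end{prop}

Put $p=\frac12(P+P')$. Let $h=\sum_{k\ne0}h_ke^{\ii kt}$ be a real trigonometric polynomial. Let $M_h$ be the total mass of the measure $\varpi(t)e^{\frac\gamma2Y(t)}dt$, where
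\[
\varpi(t)=(2\sin\tfrac t2)^{-\frac{\alpha\gamma}2}e^{\frac\gamma2(pt+h(t))}.
\]
We write $[\,\cdot\,]$ for the average with respect to this measure divided by $M_h$, and $[\![\,\cdot\,]\!]$ for the average over two independent points $t,t'$.

\begin{lemma}\label{lem:loop}
For every trigonometric polynomial $v$ with $v(0)=0$,
\[
\E\Big[M_h^s\Big(s\Big[v'+\frac\gamma2v\Big(p+h'-\frac\alpha2\cot\frac t2\Big)\Big]-\frac{\gamma^2}8s(s-1)\Big[\!\!\Big[(v(t)-v(t'))\cot\frac{t-t'}2\Big]\!\!\Big]\Big)\Big]=0.
\]
\end{lemma}
\begin{proof}
Replace $Y$ by $Y_r$, whose covariance function is $C_r(t)=-2\log|1-r^2e^{\ii t}|$. Replace $\varpi$ by $\varpi_\varepsilon=\varpi\cdot\big(\frac{\sin(t/2)}{\varepsilon+\sin(t/2)}\big)^3$. As $\alpha\gamma/2<2$, the function $\varpi_\varepsilon$ is $C^1$ on $[0,2\pi]$ and vanishes at the endpoints. Hence $\int_0^{2\pi}(v\varpi_\varepsilon e^{\frac\gamma2Y_r})'dt=0$.

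Multiply this identity by $s$ times the regularized $M_h^{s-1}$ and take expectations. Remove $Y_r'(t)$ by Gaussian integration by parts. Since $C_r'$ is odd, we obtain for the regularized measure
\[
\E\Big[M_h^s\Big(s\big[v'+v\varpi_\varepsilon'/\varpi_\varepsilon\big]+\frac{\gamma^2}8s(s-1)\big[\!\big[(v(t)-v(t'))C_r'(t-t')\big]\!\big]\Big)\Big]=0.
\]
Both averaged functions are bounded uniformly in $r$ and $\varepsilon$, because $v(0)=0$ and $|C_r'(t)|\le|\cot\frac t2|$.

First let $r\uparrow1$. Then $C_r'(t)\to-\cot\frac t2$ locally uniformly away from $2\pi\ZZ$. The GMC measure has no atoms, so the averages converge in probability. The regularized mass has the law of a conditional expectation of its limit, since $Y$ has the law of $Y_r$ plus an independent field. By Jensen's inequality, its $s$th power is bounded in $L^{1+\delta}$. So the expectations converge.

Now let $\varepsilon\downarrow0$. The masses increase to $M_h$, and dominated convergence gives the lemma.
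\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:kernel}]
Let $\Xi(h)=\E[M_h^s]$, $x_k=h_k$ and $y_k=h_{-k}$. By the Cameron--Martin theorem,
\begin{equation}\label{eq:CM}
\mathcal K(x,y)=\exp\Big(\frac12\sum_{k\ge1}kx_ky_k+\frac\alpha2h(0)\Big)\,\Xi(h).
\end{equation}
This extends $\Xi$ holomorphically to independent $x$ and $y$. Write $\partial_k=\partial/\partial h_k$ for $k\ne0$, and let $\partial_0$ be multiplication by $\gamma s/2$. With $z=e^{\ii t}$, for all $k,l\in\ZZ$ we have
\[
\frac\gamma2s\,\E\big[M_h^s[z^k]\big]=\partial_k\Xi,\qquad
\frac{\gamma^2}4s(s-1)\,\E\big[M_h^s[z^k][z^l]\big]=\Big(\partial_k\partial_l-\frac\gamma2\partial_{k+l}\Big)\Xi.
\]
Take $v=z^n-1$ with $n\ge1$ in Lemma~\ref{lem:loop}. With $z'=e^{\ii t'}$, we use the identity
\[
(z^n-z'^n)\cot\frac{t-t'}2=\ii\Big(z^n+z'^n+2\sum_{a+b=n}z^az'^b\Big)
\]
and its case $z'=1$. After dividing by $\ii$, we find that $\Xi$ is annihilated by
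\[
\Big(nQ-\ii p-\frac\alpha2-\partial_0\Big)\partial_n+\Big(\ii p-\frac\alpha2\Big)\partial_0+\sum_{k\ne0}kh_k(\partial_{k+n}-\partial_k)-\sum_{a+b=n}\partial_a\partial_b-\alpha\sum_{a=1}^{n-1}\partial_a.
\]
Put $d_k=\partial_k+\frac\alpha2$, so that $d_0=\frac\ii2(P-P')$. The operator becomes
\[
(nQ-\ii P)d_n+\sum_{k\ne0}kh_k(d_{k+n}-d_k)-\sum_{a+b=n}d_ad_b-\Delta(P)+\Delta(P')-n\Delta_\alpha.
\]
Passing from $\Xi$ to $\mathcal K$ by \eqref{eq:CM} replaces $d_k$ with $\partial_k-\frac{|k|}2h_{-k}$ for $k\ne0$. The mixed terms $x_ky_{k+n}$, $x_ky_k$ and $y_a\partial_{x_b}$ then cancel in pairs, and we are left with
\begin{equation}\label{eq:kernelward}
(L_n^P-L_0^P)_x\,\mathcal K-(L_{-n}^{-P'}-L_0^{-P'})_y\,\mathcal K=n\Delta_\alpha\mathcal K.
\end{equation}
The reflection $t\mapsto2\pi-t$ exchanges $x$ with $y$ and $(P,P')$ with $(-P',-P)$, up to a constant factor in $\mathcal K$. So \eqref{eq:kernelward} also holds for $n<0$. Taking adjoints in $y$ shows that $F\mapsto(\mathcal K(x,\cdot),F)$ satisfies \eqref{eq:V}. Its top matrix element is $\E[M^s]$.

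Suppose that $\E[M^s]=0$. Then $\mathcal K=0$, by the uniqueness noted after \eqref{eq:V}. By \eqref{eq:K}, all finite dimensional Fourier transforms of the complex measure $M^sd\mathbb P$ would vanish. This is impossible, because $M^s\ne0$ almost surely.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:moment}}
We first prove convergence. Suppose that all $|q_j|\le r<1$, so that $\|T_k\|\le r^{2k}$. Writing $\xi=(1+T_k)w$, we have
\[
|\xi|^2-2\Re\,\xi^*T_k(1+T_k)^{-1}\xi=|w|^2-|T_kw|^2\ge\frac{1-r^{2k}}{1+r^{2k}}|\xi|^2.
\]
Therefore
\[
|W(q)|\le C(r)\prod_{j=1}^N\exp\Big(\sum_{k\ge1}\lambda_k|\xi_k^j|^2\Big),\qquad\lambda_k:=\frac{2r^{2k}}{1+r^{2k}}<1.
\]
The $j$th factor depends only on $Y^j$ and has finite mean. Weighting by it changes the mean of $\zeta^j_k$, and increases its variance, by $O(r^{2k})$. Under the weighted law, $Y^j$ is thus a copy of $Y$ plus an independent continuous Gaussian process. The supremum of that process has all exponential moments, so $|M_j^{s_j}|$ remains integrable.

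This gives a dominating function for $|q_j|\le r$. Hence \eqref{eq:moment} converges absolutely and is holomorphic on $\D^N$, and its Taylor series can be computed under the expectation.

It remains to compute the trace \eqref{eq:necklace}. In the variables $u_k=\sqrt{k/2}\,x_k$, the form $(F_1,F_2)$ is the mean of $F_1(\bar u)F_2(u)$ over independent standard complex Gaussians $u_k$. By Proposition~\ref{prop:kernel}, the operator $\E[M_j^{s_j}]\,q_j^{2\mathsf N}V_j$ has kernel
\[
\E\Big[M_j^{s_j}\prod_{k\ge1}\exp\Big(\sqrt2\big(q_j^{2k}u_k\bar\xi_k^j+\bar u_k'\xi_k^j\big)-q_j^{2k}u_k\bar u_k'\Big)\Big]
\]
in the variables $(u,\bar u')$. To take the trace, we substitute $(u,u')=(w_{j-1},w_j)$ in the $j$th kernel, multiply the kernels, and integrate over Gaussian $w_1,\dots,w_N$, where $w_0=w_N$. Each coefficient in $q$ is a finite sum of matrix elements, so we may do this before taking the expectation over the fields $Y^j$. Mode $k$ contributes
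\[
\int_{\CC^N}e^{-w^*(1+T_k)w+\sqrt2(\xi_k^*T_kw+w^*\xi_k)}\frac{d^{2N}w}{\pi^N}=\frac{\exp\big(2\,\xi_k^*T_k(1+T_k)^{-1}\xi_k\big)}{\det(1+T_k)}.
\]
The product over $k$ is $W(q)$, which proves (a).

All the free field modules have the same underlying vector space, so this computation is also valid when $P_{N+1}\ne P_1$. At $q_1=0$, the operator $q_1^{2\mathsf N}$ is the projection onto level $0$, and the trace is the comb block. This proves (b).\qed

\begin{remark}\label{rmk:GRSS}
Let $N=1$, $P_1=P_2=P$ and $q\in(0,1)$. By \cite[Section 2.2 and Lemma 2.12]{GRSS}, the probabilistic block of that paper equals
\[
\prod_{k\ge1}(1-q^{2k})^{-1}\,\E\big[e^{\frac\alpha2h(0)}\,\Xi(h)\big]\big/\E[M^s].
\]
Here $h$ is a real random function whose modes $u_k=\sqrt{k/2}\,h_k$ are independent complex Gaussians with variances $q^{2k}/(1-q^{2k})$. By \eqref{eq:K} and \eqref{eq:CM},
\[
e^{\frac\alpha2h(0)}\Xi(h)=\E\Big[M^s\prod_ke^{-2|u_k|^2+\sqrt2(u_k\bar\xi_k+\bar u_k\xi_k)}\,\Big|\,h\Big].
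\]
The mean of the $k$th factor over $u_k$ is $\frac{1-q^{2k}}{1+q^{2k}}\exp\big(\frac{2q^{2k}}{1+q^{2k}}|\xi_k|^2\big)$. So their block is exactly \eqref{eq:moment}.
\end{remark}

\appendix
\section{The law of the welded curve}\label{sec:law}

We prove Lemma~\ref{lem:law} by the reweighting method of \cite{AHS2,ACSW}. Put $a=Q-\gamma$, so that $a^2=Q^2-4$. A quantum surface is a domain with a field, modulo the change of coordinates $\phi\mapsto\phi\circ f+Q\log|f'|$. We use four known results. The first three hold up to multiplicative constants.
\begin{enumerate}
\item[(i)] \cite{ARS} The law $\mathrm{QD}$ of the quantum disk with one interior marked point is that of $(\D,\mathsf h_\D-\gamma\log|z|+\mathbf m,0)$. Here $\mathsf h_\D$ is the free boundary Gaussian free field with boundary trace $Y$, and $\mathbf m$ is independently sampled from $e^{-am}dm$. We write $\mathrm{QD}=\int\mathrm{QD}(\ell)\,d\ell$ for the disintegration by boundary length.
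\item[(ii)] \cite{AHS2} Embed the two-pointed quantum sphere $\mathrm{QS}_2$ in $(\widehat\CC,0,\infty)$ and apply a dilation sampled from Haar measure. The resulting field is $\mathsf h-\gamma\log|z|-2a\log^+|z|+\mathbf c$. Here $\mathsf h$ is the whole plane Gaussian free field, with covariance $-\log|z-z'|$ on $\D$, and $\mathbf c$ is independently sampled from $e^{-2a\mathbf c}d\mathbf c$.
\item[(iii)] \cite{AHS1}, \cite[Proposition 6.5]{ACSW} As laws of curve-decorated quantum surfaces,
\[
\mathrm{QS}_2\otimes\mu=\int_0^\infty\ell\,\mathrm{Weld}(\mathrm{QD}(\ell),\mathrm{QD}(\ell))\,d\ell,
\]
where the disks are welded by boundary length with a uniform shift.
\item[(iv)] \cite[Theorem 1.3]{ACSW} For $\gamma\in(0,2]$ and real $\lambda$, the integral $\int e^{\lambda\theta}d\nu$ is finite if and only if $\lambda<1-\gamma^2/8$. It is then a constant multiple of $\pi x/\sin(\pi x)$, where $x^2=(1-\gamma^2/4)^2+\lambda\gamma^2/2$.
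\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{lem:law}]
The number $\mathbf m$ is a function of the pointed quantum disk. Indeed, it is the limit as $r\uparrow1$ of the average of the field on $\{|z|=r\}$. Let $\mathbf m,\mathbf m'$ be its values for the two disks in (iii). We multiply both sides of (iii) by $e^{a(\mathbf m+\mathbf m')}\mathbf 1_{1\le\ell\le2}$ and compare the laws of the curve.

Under $e^{a\mathbf m}\mathrm{QD}$, the variable $\mathbf m$ has Lebesgue measure as its law. The boundary length is $e^{\gamma\mathbf m/2}$ times a function of $Y$. So under $e^{a\mathbf m}\mathrm{QD}(\ell)$, the field $Y$ has its original law, multiplied by a constant times $1/\ell$. The right side of (iii) therefore becomes a finite multiple of the welding in Definition~\ref{def:weld}.

On the left side, we use $\mu=d\rho\otimes\nu$ to move the dilation from the curve to the field. We obtain the field in (ii) and an independent curve $\eta/5\subset\D$, where $\eta$ has law $\nu$. Condition on this curve. Let $e^{\rho}$ be its capacity and $e^{\rho_0}$ its conformal radius at $0$, so that $\theta=\rho-\rho_0$. The change of coordinates and the mean value property give
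\[
\mathbf m=\mathbf c+a\rho_0+Z,\qquad\mathbf m'=\mathbf c+a\rho+Z',
\]
where $Z$ and $Z'$ are the averages of $\mathsf h$ against harmonic measure from $0$ and from $\infty$. By the mean value property again,
\[
\E[Z^2]=-\rho_0,\qquad\E[Z'^2]=\E[ZZ']=-\rho.
\]
After the reweighting, $\mathbf c$ has Lebesgue measure as its law, and its integral over $\{1\le\ell\le2\}$ is a constant. So the density of the curve with respect to $\nu$ is proportional to
\[
e^{a^2(\rho_0+\rho)}\,\E\big[e^{a(Z+Z')}\big]=e^{a^2(\rho_0-\rho)/2}=e^{(2-Q^2/2)\theta}.
\]
This identifies the law of the curve up to rotation. Both laws are rotation invariant, so the first claim follows.

Finally, take $\lambda=2-\frac12(Q^2+P^2)$ in (iv). The condition $\Re\lambda<1-\gamma^2/8$ is equivalent to $P\in\cP$, and $x^2=-\gamma^2P^2/4$. Dividing by the value at $P=0$ gives
\[
\E[e^{-P^2\theta/2}]=\frac{\pi\gamma P/2}{\sinh(\pi\gamma P/2)}.
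\]
This holds first for real $P^2>-4/\gamma^2$, and then on all of $\cP$ by analyticity.
\end{proof}

\end{document}
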